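\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Cent}{\mathrm{C}}
\newcommand{\EE}{\mathbb{E}}
\begin{document}

\title{Strong completeness and uniform bounds:\\ a short proof of the Nikolov--Segal theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nikolov and Segal showed that all subgroups of finite index in a finitely generated profinite group are open. They did so by bounding the width of locally finite words in finite $d$-generator groups, and they obtained such a bound for simple commutators too. We give a short proof of these results. The analysis of equations that occupies most of the earlier proofs is replaced by one second-moment estimate, which is read off from the characters of a normal subgroup.

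The argument also shows that the commutator width of a finite $d$-generator group is $O(d)$.
\end{abstract}

\section*{Contents}

\noindent\S 1. \ Introduction

\noindent\S 2. \ The Key Theorem

\noindent\S 3. \ Proof of the Key Theorem

\noindent\S 4. \ The first inequality: random conjugates generate

\noindent\S 5. \ The second inequality: random products spread out

\section{Introduction}

In a profinite group every open subgroup has finite index. When the converse holds the group is called \emph{strongly complete}, and its topology can then be recovered from its multiplication. An infinite Cartesian power of a group of prime order shows that some finiteness hypothesis is needed. Serre proved that finite generation, in the topological sense, is enough for pro-$p$ groups. Nikolov and Segal \cite{NS1,NS2} settled the general case.

\begin{theorem}\label{strong}
If $G$ is a finitely generated profinite group, then all subgroups of finite index in $G$ are open.
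\end{theorem}

Behind this lies their main result on finite groups. For a group word $w$, the \emph{$w$-values} in a group $G$ are the elements $w(g_1,g_2,\ldots)^{\pm1}$, and $w(G)$ is the subgroup that they generate algebraically. The word is \emph{$d$-locally finite} if $F_d/w(F_d)$ is finite, where $F_d$ is the free group of rank $d\geq1$.

\begin{theorem}\label{words}
Fix $d$, and a word $w$ that is $d$-locally finite or is one of the left-normed commutators $[x_1,\ldots,x_n]$. There is an integer $f=f(w,d)$ such that, whenever $G$ is a finite group with $d$ generators, $w(G)$ consists of the products of $f$ $w$-values.
\end{theorem}

The purpose of this paper is to give a short and complete proof of both theorems. No result of \cite{NS1}, \cite{NS2} or their sequel \cite{NS3} is assumed. Like those papers, we depend on the classification of the finite simple groups; it enters through four published facts, (S1)--(S4) below.

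\subsection*{Profinite results}

The passage from finite to profinite groups is the same as in \cite{NS1}, and we recall it first.

\begin{theorem}\label{open}
If $w$ is $d$-locally finite, then $w(G)$ is open in every $d$-generator profinite group $G$.
\end{theorem}

To derive this from Theorem \ref{words}, let $X$ be the compact set of products of $f$ $w$-values in $G$. Then $w(G)\subseteq XU$ for every open normal subgroup $U$, so $w(G)=X$ and $w(G)$ is closed. The finite continuous quotients of $G/w(G)$ are images of $F_d/w(F_d)$. Their orders are therefore bounded, and $w(G)$ is open.

For Theorem \ref{strong} it is enough to consider a normal subgroup $K$ of finite index in a $d$-generator profinite group $G$. The kernels of the finitely many homomorphisms $F_d\rightarrow G/K$ intersect in a subgroup of finite index in $F_d$, generated by $w_1,\ldots,w_r$, say. Let $w$ be the product of the words $w_i$, written in disjoint sets of variables. Then $w(F_d)$ contains every $w_i$, so $w$ is $d$-locally finite. Every $w_i$ is a law of $G/K$, so $w(G)\leq K$. By Theorem \ref{open}, $K$ is open.

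\subsection*{Uniform bounds for finite groups}

Theorem \ref{words} will follow from the next two results, in which $c$ is an absolute constant.

\begin{theorem}\label{comm}
If $H$ is a normal subgroup of a finite $d$-generator group $G$, then each element of $[H,G]$ is a product of $cd$ commutators $[h,g]$ with $h\in H$ and $g\in G$.
\end{theorem}

The bound in \cite{NS1} is $12d^3+O(d^2)$, and we know of no earlier linear one. It cannot be less than $\lfloor d/2\rfloor$, as the relatively free groups of class $2$ and odd prime exponent show. By the compactness argument just used, Theorem \ref{comm} implies that $[H,G]$ is closed whenever $H$ is a closed normal subgroup of a finitely generated profinite group $G$.

For the second result, let $G=\langle y_1,\ldots,y_d\rangle$ and $H\vartriangleleft G$, and put
\[
B_H(y)=\{y^{-a}y^{b}\mid a,b\in H\},\qquad P_H=B_H(y_1)\cdots B_H(y_d).
\]
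We write $X^{\ast n}$ for the set of products of $n$ elements of a set $X$.

\begin{theorem}\label{classes}
If $G=\langle y_1,\ldots,y_d\rangle$ is finite and $H\vartriangleleft G$, then $[H,G]=P_H^{\ast cd}$.
\end{theorem}

Here are the facts that we quote. The numbers $s\geq2$, $\beta\geq1$ and $c_0$ are absolute integer constants, and `simple' always means `finite non-abelian simple'.

\begin{description}
\item[(S1)] The outer automorphism group of a simple group is soluble (\cite{GLS}, \S7.1).

\item[(S2)] Every finite quasisimple group $S$ satisfies
\[
\sum_{1\neq\theta\in\Irr(S)}\theta(1)^{-s}\leq\frac15 .
\]

\item[(S3)] A finite group has at most $e^{\beta}$ core-free maximal subgroups of index $e$ (Pyber; see \cite{Lu}, Theorem 1.3). We use this only to count subgroups that meet a non-abelian minimal normal subgroup non-trivially, a case due to Mann and Shalev (\cite{MS}, proof of Corollary 2).

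\item[(S4)] If $X$ is a union of conjugacy classes of a simple group $S$ and $|X|^n\geq|S|$, then $X^{\ast c_0n}=S$ (\cite{LS1}, Theorem 1.1).
\end{description}

Fact (S2) is a weak form of results of Liebeck and Shalev. As all the degrees involved are at least $2$, it only asks that the sum be bounded for some fixed exponent. For quasisimple groups of Lie type, the number of irreducible characters of degree at most $n$ is bounded by a fixed polynomial in $n$ (\cite{LS3}; see also \cite{LTT}, Theorem 9.1). Alternating groups are covered by \cite{LS2}, Theorem 1.1. For $n\geq8$ the double cover of $\mathrm{Alt}(n)$ has at most $2^{n+1}$ conjugacy classes, and its faithful irreducible characters have degree at least $2^{(n-3)/2}$ (see \cite{KT}). Only finitely many quasisimple groups remain.

\subsection*{Arrangement of the paper}

From now on all groups other than free groups and their evident quotients are finite. In \S2 we state a Key Theorem and deduce Theorems \ref{comm}, \ref{classes} and \ref{words} from it. In \S3 the Key Theorem is reduced to two inequalities, which are proved in \S4 and \S5.

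\subsection*{Historical remarks}

Segal \cite{Sg} treated prosoluble groups, and the general theorems were proved in \cite{NS1,NS2}. The simplest earlier proof known to us is the second one of Nikolov and Segal \cite{NS3}. It replaces \cite{NS2} by an application of the `Gowers trick', but it still quotes propositions from \cite{NS1} and needs a long combinatorial reduction for semisimple groups. Theorem \ref{classes} is a version of Theorem 1.2 of \cite{NS3}, with a smaller bound. The results of \cite{NS1,NS3} on power subgroups are not needed for Theorems \ref{strong} and \ref{words}, and we do not reprove them.

The framework used here comes from \cite{Sg} and \cite{NS1}. This includes the notions of acceptable and quasi-minimal normal subgroup, the division of a group into layers in \S2, the plan of lifting a solution while keeping certain tuples generating, and the sum over maximal subgroups in \S4. Facts (S1), (S3) and (S4) are also among the tools of \cite{NS1} and \cite{NS3}. The character method for products of conjugacy classes goes back to Frobenius. Its use for second moments is due to Diaconis and Shahshahani \cite{DS}, and its combination with (S2) to Liebeck and Shalev \cite{LS2,LS3}. Frobenius formulas for classes in a coset are also known; see for instance \cite{Sh}.

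The simplification has two main sources. First, we apply the character method to the quasi-minimal normal subgroup itself. This does the work of the quadratic maps, word combinatorics and twisted commutators of \cite{NS1}, \S\S6--11, and of \cite{NS2}. Second, we never estimate the number of solutions of an individual equation. We show only that a generating tuple can be adjusted so that its product reaches more than half of a coset, and then we multiply two such tuples. The linear bound comes from a further observation in \S4, that complements can be counted with weights whose sum is at most $1$.

\subsection*{Notation}

We write $x^y=y^{-1}xy$, $x^{-y}=(x^y)^{-1}$ and $[x,y]=x^{-1}x^y$. For a subgroup $H$, the symbols $[H,y]$ and $\mathfrak{c}(H,H)$ denote the \emph{sets} $\{[h,y]\mid h\in H\}$ and $\{[h,h']\mid h,h'\in H\}$. Cartesian powers are written $H^{(m)}$. Random elements of a group are uniformly distributed, and $\EE$ denotes expectation.

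The identities
\begin{equation}\label{ident}
y^{-a}y^{b}=[a,y][b,y]^{-1}=[b^{-1}a,\,y^{b}]
\end{equation}
show that $[H,y]\subseteq B_H(y)\subseteq[H,G]$, and that each element of $P_H$ is a product of $d$ commutators $[h,g]$ with $h\in H$, $g\in G$. The set $B_H(y)$ contains $1$ and is closed under inversion and under conjugation by $H$. Subsets of $H$ that are closed under conjugation commute with one another, so $P_H$ has the same three properties. In a quotient of $G$ we form these sets using the images of $y_1,\ldots,y_d$.

\section{The Key Theorem}

Throughout, $G=\langle y_1,\ldots,y_d\rangle$, and $k$ is the absolute constant
\[
k=\max\{s+4,\ 2\beta+8\}.
\]

\noindent\textbf{Definition} A chief factor of $G$ is \emph{short} if it is simple or is the direct product of two simple groups. A normal subgroup $H$ is \emph{acceptable} if $H=[H,G]$ and no chief factor of $G$ inside $H$ is short.

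\medskip

\noindent\textbf{Key Theorem} \ \emph{Let $H\vartriangleleft G$. Suppose either that $H$ is acceptable, or that $H$ is a minimal normal subgroup which is a direct product of at least two simple groups. Then $H=P_H^{\ast2k}$.}

\medskip

We take this for granted in the present section. The first lemma, whose idea goes back to Stroud, disposes of the condition $H=[H,G]$.

\begin{lemma}\label{noshort}
If $H\vartriangleleft G$ and no chief factor of $G$ inside $H$ is short, then $[H,G]=P_H^{\ast(2k+1)}$.
\end{lemma}

\begin{proof}
Put $H_0=H$ and $H_{i+1}=[H_i,G]$. We claim that
\[
[H,G]=[H,y_1]\cdots[H,y_d]\cdot H_{i+1}\qquad(i\geq0).
\]
This is trivial for $i=0$. In passing from $i$ to $i+1$ we may suppose that $H_{i+2}=1$. Then $H_{i+1}$ is central in $G$, and the commutator map on $H_i\times G$ is multiplicative in each variable. Hence every element of $H_{i+1}$ has the form $\prod_j[u_j,y_j]$ with $u_j\in H_i$. These central factors can be absorbed, because $[u_j,y_j][h,y_j]=[u_jh,y_j]$ for $h\in H$. This proves the claim.

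For large $i$ the subgroup $H_{i+1}$ is acceptable, and the Key Theorem gives $H_{i+1}\subseteq P_H^{\ast2k}$.
\end{proof}

The next lemma isolates the short chief factors of a perfect normal subgroup in a single layer, and deals with that layer.

\begin{lemma}\label{layer}
Let $R$ be a perfect normal subgroup of $G$, and let $K$ be the intersection of the maximal normal subgroups of $R$ (with $K=1$ if $R=1$). Then

\emph{(i)} no chief factor of $G$ inside $K$ is short;

\emph{(ii)} $R=\mathfrak{c}(R,R)^{\ast s}\,[K,G]$;

\emph{(iii)} $R=P_R^{\ast\ell}K$, where $\ell=\max\{2k,\,c_0d\}$.
\end{lemma}

\begin{proof}
Note that $K\vartriangleleft G$ and that $R/K$ is a direct product of simple groups.

(i) Suppose that $U/V$ is a short chief factor with $U\leq K$, and let $S$ be one of its simple factors. Being perfect, $R$ normalizes $S$, and by (S1) it induces only inner automorphisms on $S$. It induces all of them, since $U\leq R$. Thus $R/\Cent_R(S)\cong S$, whence $U\leq K\leq\Cent_R(S)$. This is impossible, as $S$ is non-abelian.

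(ii) The group $R/[K,G]$ is a perfect central extension of $R/K$, so it is a central product of quasisimple groups. It suffices to show that each element $x$ of a quasisimple group $S$ is a product of $s$ commutators. By Frobenius's formula the number of such expressions is
\[
|S|^{2s-1}\sum_{\theta\in\Irr(S)}\theta(x)\theta(1)^{1-2s}.
\]
The trivial character contributes $1$ to the sum. The others contribute at most $\sum_{\theta\neq1}\theta(1)^{2-2s}\leq1/5$ in absolute value, by (S2).

(iii) We may suppose that $K=1$. Then $R=T_1\times\cdots\times T_r$, where the $T_i$ are non-abelian minimal normal subgroups of $G$. By (\ref{ident}) we have $B_R(y)=\prod_iB_{T_i}(y)$, so it is enough to treat one factor $T$. If $T$ is not simple, the Key Theorem applies. Suppose that $T$ is simple. The subgroups $\Cent_T(y_j)$ intersect trivially, so one of them has index at least $|T|^{1/d}$. For this $j$,
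\[
|B_T(y_j)|\geq|[T,y_j]|=|T:\Cent_T(y_j)|\geq|T|^{1/d},
\]
and (S4) gives $T=B_T(y_j)^{\ast c_0d}\subseteq P_T^{\ast c_0d}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{comm} and \ref{classes}]
Let $R$ be the last term of the derived series of $H$, define $K$ as in Lemma \ref{layer}, and write $P=P_H$. Lemma \ref{noshort} applies both to the soluble subgroup $H/R$ of $G/R$ and to the subgroup $K$ of $G$. Therefore
\[
[H,G]\subseteq P^{\ast(2k+1)}R,\qquad[K,G]\subseteq P^{\ast(2k+1)}.
\]
With Lemma \ref{layer}(ii), this expresses each element of $[H,G]$ as a product of $(4k+2)d+s$ commutators of the required kind. Theorem \ref{comm} follows.

Now let $x,u\in R$. By Lemma \ref{layer}(iii) there is $x_0\in P^{\ast\ell}$ with $x\in x_0K$. Modulo $[K,G]$ the subgroup $K$ is central, so
\[
[x,u]\equiv[x_0,u]=x_0^{-1}x_0^{u}\in P^{\ast2\ell}.
\]
Lemma \ref{layer}(ii) now gives $R\subseteq P^{\ast2\ell s}[K,G]$. Hence $[H,G]=P^{\ast(4k+2+2\ell s)}$, which proves Theorem \ref{classes}.
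\end{proof}

\noindent\textbf{Remark.} Mar\'oti and Pyber \cite{MP} extended (S4) as follows: normal subsets of a simple group $S$ have product $S$ as soon as the product of their sizes is at least a certain fixed power of $|S|$. Since $\prod_j|B_T(y_j)|\geq|T|$, this makes $\ell$ an absolute constant. The exponent $cd$ in Theorem \ref{classes} can therefore be replaced by an absolute constant, though we shall not need this.

\medskip

\begin{proof}[Proof of Theorem \ref{words}]
The set of $w$-values contains $1$ and is closed under inversion and conjugation.

Suppose first that $w$ is $d$-locally finite. Then $w(F_d)$ is finitely generated, so it is generated by finitely many $w$-values, say by $r$ of them. Consequently $G_1=w(G)$ is generated by $r$ $w$-values $v_1,\ldots,v_r$ of $G$. Theorem \ref{classes}, applied to $G_1$ with these generators, shows that every element of $G_1'$ is a product of $2cr^2$ $w$-values.

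On the additive group $\mathbb{Z}$ the word $w$ is a linear form, so its values make up a subgroup $q\mathbb{Z}$. Here $q\geq1$, since $\mathbb{Z}/q\mathbb{Z}$ is an image of $F_d/w(F_d)$. It follows that in any group all $q$th powers are $w$-values, and hence that each power of $v_j$ is a product of $q$ $w$-values. As $G_1=\langle v_1\rangle\cdots\langle v_r\rangle G_1'$, we may take $f=qr+2cr^2$.

Now let $w_n=[x_1,\ldots,x_n]$, with $w_1=x_1$. We show by induction that each element of the lower central term $\gamma_n(G)$ is a product of $(cd)^{n-1}$ $w_n$-values; this suffices, as $w_n(G)\leq\gamma_n(G)$. The case $n=1$ is trivial. For $n>1$, Theorem \ref{comm} writes each element of $\gamma_n(G)$ as a product of $cd$ commutators $[h,g]$ with $h\in\gamma_{n-1}(G)$. The identities
\[
[uv,g]=[u,g]^{v}[v,g],\qquad[u^{-1},g]=\bigl([u,g]^{u^{-1}}\bigr)^{-1}
\]
show that if $h$ is a product of $t$ $w_{n-1}$-values, then $[h,g]$ is a product of $t$ $w_n$-values. This completes the induction.
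\end{proof}

\section{Proof of the Key Theorem}

\subsection*{The general idea}

Put $m=2dk$, and let $\mathbf{g}=(g_1,\ldots,g_m)$ consist of $k$ successive copies of
\[
(y_1^{-1},y_1,\ y_2^{-1},y_2,\ \ldots,\ y_d^{-1},y_d).
\]
For $\mathbf{z},\mathbf{a}\in G^{(m)}$ write
\[
\mathbf{z}^{\mathbf{a}}=(z_1^{a_1},\ldots,z_m^{a_m}),\qquad\pi(\mathbf{z})=z_1\cdots z_m,\qquad\langle\mathbf{z}\rangle=\langle z_1,\ldots,z_m\rangle .
\]
An \emph{$H$-tuple} is a tuple $\mathbf{g}^{\mathbf{a}}$ with $\mathbf{a}\in H^{(m)}$. The products $\pi(\mathbf{z})$ of the $H$-tuples are exactly the elements of $P_H^{\ast k}$.

We want to write a given $h\in H$ as $\pi(\mathbf{z})\pi(\mathbf{z}')$, where $\mathbf{z}$ and $\mathbf{z}'$ are $H$-tuples and each of them generates $G$. Suppose that this has been done modulo a suitable normal subgroup $N$, and conjugate the entries of $\mathbf{z}$ by independent random elements of $N$. The new tuple will usually generate $G$, and its product will be almost evenly spread over a coset of $N$. So generating tuples reach more than half of this coset. The same holds for $\mathbf{z}'$, and the pigeonhole principle then produces an exact solution.

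\subsection*{Quasi-minimal normal subgroups}

A normal subgroup $N$ of $G$ is \emph{quasi-minimal} if it is minimal subject to $N=[N,G]\neq1$. Given such a subgroup, let $Z$ be its intersection with the hypercentre of $G$, and put $M=N/Z$.

\begin{lemma}\label{qmn}
\emph{(i)} $Z<N$, and $Z$ contains every normal subgroup of $G$ that is properly contained in $N$. Thus $M$ is a chief factor of $G$. Moreover $\Cent_M(G)=1$ and $[Z,N]=1$.

\emph{(ii)} If $M$ is a direct product of $n$ simple groups, then $N$ is a central product of $n$ quasisimple groups, which $G$ permutes transitively.

\emph{(iii)} If $L$ is a maximal subgroup of $G$ and $LN=G$, then $Z\leq L$.
\end{lemma}

\begin{proof}
(i) Since $N=[N,G]\neq1$, the hypercentre does not contain $N$. If $V<N$ is normal in $G$, then the series $V\geq[V,G]\geq[V,G,G]\geq\cdots$ reaches $1$, by the minimality of $N$; so $V\leq Z$. The chief factor $M$ satisfies $[M,G]=M$, so $\Cent_M(G)=1$. Finally, $N$ lies in $\gamma_i(G)$ for every $i$, and $\gamma_i(G)$ centralizes the $i$th term of the upper central series.

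(ii) Here $N'\not\leq Z$, so $N'=N$ by (i). Thus $N$ is a perfect central extension of $M$. It is therefore the central product of the derived groups of the preimages of the simple factors of $M$.

(iii) Otherwise $G=LZ$ and $N=(L\cap N)Z$. The proper subgroup $L\cap N$ of $N$ is normalized by $L$ and centralized by $Z$. It is therefore normal in $G$, so it lies in $Z$. This gives $N=Z$, a contradiction.
\end{proof}

The subgroups $\Cent_M(y_j)$ intersect trivially, and so
\begin{equation}\label{centralizers}
\prod_{j=1}^{d}|M:\Cent_M(y_j)|\geq|M|.
\end{equation}
There is a companion to this inequality for actions on direct products, which will be used in both \S4 and \S5.

\begin{lemma}\label{cycles}
Let $G$ act on a group $A=A_1\times\cdots\times A_t$, permuting the factors transitively. For $y\in G$ let $\nu(y)$ be $t$ minus the number of cycles of $y$ on the factors.

\emph{(i)} $\nu(y_1)+\cdots+\nu(y_d)\geq t-1$.

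\emph{(ii)} For each $y$ there is a set $I$ of $\nu(y)$ indices such that, for random $a\in A$, the components $[a,y]_i\in A_i$ with $i\in I$ are independent and uniformly distributed.
\end{lemma}

\begin{proof}
(i) Join the points of each cycle of each $y_j$ by a path. The result is a connected graph with $t$ vertices and at most $\sum_j\nu(y_j)$ edges.

(ii) Consider a cycle $A_1\rightarrow A_2\rightarrow\cdots\rightarrow A_r\rightarrow A_1$ of $y$. For $2\leq i\leq r$ we have $[a,y]_i=a_i^{-1}a_{i-1}^{\,y}$, so the map
\[
(a_1,\ldots,a_r)\mapsto(a_1,[a,y]_2,\ldots,[a,y]_r)
\]
is a bijection of $A_1\times\cdots\times A_r$. Different cycles involve different components of $a$. Hence we obtain $I$ by omitting one index from each cycle.
\end{proof}

\subsection*{The two inequalities}

Both inequalities concern the following situation.

\begin{description}
\item[($\ast$)] $N$ is a quasi-minimal normal subgroup of $G$, and $M=N/Z$. The tuple $\mathbf{z}$ is a $G$-tuple with $\langle\mathbf{z}\rangle N=G$. The tuple $\mathbf{a}$ is a random element of $N^{(m)}$.
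\end{description}

\noindent\textbf{Proposition 4.1} \ \emph{Assume $(\ast)$. If $M$ is not short, then $\langle\mathbf{z}^{\mathbf{a}}\rangle=G$ with probability at least $4/5$.}

\medskip

\noindent\textbf{Proposition 5.1} \ \emph{Assume $(\ast)$, and put $\mu(x)=\Pr(\pi(\mathbf{z}^{\mathbf{a}})=x)$. If $M$ is abelian, or is a direct product of at least two simple groups, then $\sum_{x\in G}\mu(x)^2\leq\frac{6}{5}|N|^{-1}$.}

\medskip

The distribution $\mu$ is supported on the coset $\pi(\mathbf{z})N$. For any set $X$ of elements, Proposition 5.1 and the Cauchy--Schwarz inequality give $\mu(X)^2\leq\frac65|X|/|N|$. Thus
\begin{equation}\label{half}
\mu(X)\geq\frac45\quad\Longrightarrow\quad|X|\geq\frac{8}{15}|N|>\frac12|N|.
\end{equation}

\subsection*{The proof}

Suppose first that $H$ is a minimal normal subgroup and a direct product of at least two simple groups. Take $N=H$, $\mathbf{z}=\mathbf{g}$ and $X=P_H^{\ast k}$. Then $\mu(X)=1$, so $|X|>|H|/2$ by (\ref{half}). For each $h\in H$ the sets $X$ and $hX^{-1}$ must meet, and hence $H=P_H^{\ast2k}$.

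The remaining case of the Key Theorem is contained in the following statement.

\begin{proposition}\label{lift}
Let $H$ be an acceptable normal subgroup of $G$ and let $h\in H$. Then there are $H$-tuples $\mathbf{z}$ and $\mathbf{z}'$ such that
\[
h=\pi(\mathbf{z})\pi(\mathbf{z}'),\qquad\langle\mathbf{z}\rangle=\langle\mathbf{z}'\rangle=G.
\]
\end{proposition}

\begin{proof}
We use induction on $|H|$. If $H=1$, take $\mathbf{z}=\mathbf{z}'=\mathbf{g}$. Otherwise $H$ contains a quasi-minimal normal subgroup $N$ of $G$, and the chief factor $M=N/Z$ is not short. Since $H/N$ is acceptable in $G/N$, there are $H$-tuples $\mathbf{u}$ and $\mathbf{u}'$ with
\[
h\in\pi(\mathbf{u})\pi(\mathbf{u}')N,\qquad\langle\mathbf{u}\rangle N=\langle\mathbf{u}'\rangle N=G.
\]
Put
\[
X=\{\pi(\mathbf{u}^{\mathbf{a}})\mid\mathbf{a}\in N^{(m)},\ \langle\mathbf{u}^{\mathbf{a}}\rangle=G\},
\]
and define $X'$ from $\mathbf{u}'$ in the same way. By Proposition 4.1 and (\ref{half}), each of $X$ and $X'$ has more than $|N|/2$ elements. Both $X$ and $hX'^{-1}$ lie in the coset $\pi(\mathbf{u})N$, so they meet. Thus $h=\pi(\mathbf{u}^{\mathbf{a}})\pi(\mathbf{u}'^{\mathbf{a}'})$ for certain generating $H$-tuples $\mathbf{u}^{\mathbf{a}}$ and $\mathbf{u}'^{\mathbf{a}'}$.
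\end{proof}

\section{The first inequality: random conjugates generate}

\begin{proposition}\label{first}
Assume $(\ast)$. If $M$ is not short, then $\langle\mathbf{z}^{\mathbf{a}}\rangle=G$ with probability at least $4/5$.
\end{proposition}

We always have $\langle\mathbf{z}^{\mathbf{a}}\rangle N=G$. So if $\mathbf{z}^{\mathbf{a}}$ fails to generate $G$, its entries lie in a maximal subgroup $L$ with $LN=G$. Every such $L$ contains $Z$, by Lemma \ref{qmn}(iii). We may therefore factor out $Z$, and assume throughout this section that $N=M$ is a minimal normal subgroup of $G$.

Let $\mathcal{L}$ be the set of maximal subgroups $L$ with $LN=G$. For $L\in\mathcal{L}$ and $y\in G$ put
\[
\varphi_L(y)=\Pr(y^a\in L),\qquad p_L=\prod_{j=1}^{d}\varphi_L(y_j),
\]
where $a$ is random in $N$. The coset $aL$ is uniformly distributed among the cosets of $L$, and $y^a\in L$ precisely when $y$ fixes $aL$. Thus $\varphi_L(y)$ is the proportion of cosets fixed by $y$, and $\varphi_L$ is a class function on $G$. The tuple $\mathbf{z}$ contains $k$ conjugates of $y_j$ for each $j$, in disjoint sets of positions. Hence
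\begin{equation}\label{union}
\Pr(\langle\mathbf{z}^{\mathbf{a}}\rangle\neq G)\leq\sum_{L\in\mathcal{L}}\prod_{i=1}^{m}\varphi_L(z_i)\leq\sum_{L\in\mathcal{L}}p_L^{k}.
\end{equation}
Let $\mathcal{L}_0$ consist of those $L\in\mathcal{L}$ for which $L\cap N=1$.

\begin{lemma}\label{complements}
$\sum_{L\in\mathcal{L}_0}p_L^k\leq2^{1-k}$.
\end{lemma}

\begin{proof}
If $L\in\mathcal{L}_0$, then $L$ meets each coset $yN$ in just one element, so $\varphi_L(y)\leq|N:\Cent_N(y)|^{-1}$. By (\ref{centralizers}), $p_L\leq|N|^{-1}\leq1/2$.

On the other hand, $p_L$ is the probability that $L$ contains $y_1^{a_1},\ldots,y_d^{a_d}$, for independent random $a_j\in N$. These elements generate $G$ modulo $N$, so if they lie in the complement $L$ then they generate it. The events belonging to different complements are therefore disjoint, and $\sum_{L\in\mathcal{L}_0}p_L\leq1$. The lemma follows from the two estimates.
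\end{proof}

\begin{lemma}\label{others}
For each $e$, at most $e^{\beta}$ members of $\mathcal{L}\setminus\mathcal{L}_0$ have index $e$ in $G$, and each of them satisfies $p_L\leq e^{-1/2}$.
\end{lemma}

\begin{proof}
Let $L$ be such a subgroup and put $D=L\cap N$. Then $1<D<N$ and $|N:D|=e$. Since $D$ is not normal in $G$, its normalizer is $L$. Hence $\Cent_G(N)\leq L$, and in particular $N$ is non-abelian. Any normal subgroup of $G$ inside $L$ meets $N$ trivially, and so centralizes $N$. Thus the core of $L$ is $\Cent_G(N)$, and the first assertion follows from (S3), applied to $G/\Cent_G(N)$.

Write $N=S_1\times\cdots\times S_n$ with the $S_i$ simple. Here $n\geq3$, because $N$ is not short, and $L$ permutes the $S_i$ transitively. Let $E$ be the product of the projections of $D$ to the $S_i$. It contains $D$ and is normalized by $L$, so the maximality of $L$ forces $E=D$ or $E=N$. If $E=N$ then $D$ is a subdirect product. By Scott's lemma (\cite{Sc}, p.~328) it is then a direct product of full diagonal subgroups, taken over the blocks of a partition of $\{S_1,\ldots,S_n\}$. These diagonal subgroups are the minimal normal subgroups of $D$, so $L$ permutes them. We are therefore in one of the two cases below.

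In either case we shall bound $\varphi_L(y)$ in terms of the permutation that $y$ induces on certain direct factors of $N$. If $\varphi_L(y)\neq0$, we can replace $y$ by an $N$-conjugate lying in $L$, which changes neither this permutation nor $\varphi_L(y)$. Since $[a,y]=y^{-a}y$, we then have
\[
\varphi_L(y)=\Pr([a,y]\in D).
\]

\textbf{Case 1:} $N=A_1\times\cdots\times A_t$ and $D=D_1\times\cdots\times D_t$, where $t\geq2$, $D_i\leq A_i$, and $L$ permutes the pairs $(A_i,D_i)$ transitively. Then $|A_i:D_i|=e^{1/t}$, and $G=LN$ permutes the $A_i$ transitively. Lemma \ref{cycles}(ii) gives $\varphi_L(y)\leq e^{-\nu(y)/t}$. By Lemma \ref{cycles}(i),
\[
p_L\leq e^{-(t-1)/t}\leq e^{-1/2}.
\]

\textbf{Case 2:} $D$ is a full diagonal subgroup of $N$. Now $e=|S_1|^{n-1}$, and an element of $D$ is determined by any one of its components. Define $\nu$ using the factors $S_i$. We claim that
\[
\varphi_L(y)\leq|S_1|^{-\nu(y)/2}.
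\]
If $\nu(y)=0$ this is trivial. If $\nu(y)\geq2$, Lemma \ref{cycles}(ii) gives $\varphi_L(y)\leq|S_1|^{1-\nu(y)}$, which is enough. If $\nu(y)=1$, we may suppose that $y$ interchanges $S_1$ and $S_2$ and normalizes $S_3$. Then $[a,y]_2$ is uniformly distributed and independent of $[a,y]_3$, so $\varphi_L(y)\leq|S_1|^{-1}$. This proves the claim, and Lemma \ref{cycles}(i) gives $p_L\leq|S_1|^{-(n-1)/2}=e^{-1/2}$.
\end{proof}

Since $k\geq2\beta+8\geq10$, the two lemmas bound the right-hand side of (\ref{union}) by
\[
2^{1-k}+\sum_{e\geq2}e^{\beta-k/2}\leq2^{-9}+\sum_{e\geq2}e^{-4}<\frac15 .
\]
Proposition \ref{first} is proved.

\section{The second inequality: random products spread out}

\begin{proposition}\label{second}
Assume $(\ast)$, and put $\mu(x)=\Pr(\pi(\mathbf{z}^{\mathbf{a}})=x)$. If $M$ is abelian, or is a direct product of at least two simple groups, then $\sum_{x\in G}\mu(x)^2\leq\frac65|N|^{-1}$.
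\end{proposition}

\subsection*{A character formula}

Let $\Irr_G(N)$ be the set of $G$-invariant irreducible characters of $N$. For $\chi\in\Irr_G(N)$ and $y\in G$ put
\[
\tau_\chi(y)=\EE_{a\in N}\,\frac{\chi([a,y])}{\chi(1)} .
\]
Then $|\tau_\chi(y)|\leq1$, and the invariance of $\chi$ makes $\tau_\chi$ a class function on $G$.

\begin{lemma}\label{formula}
$\displaystyle|N|\sum_{x\in G}\mu(x)^2=\sum_{\chi\in\Irr_G(N)}\chi(1)^2\prod_{i=1}^{m}\tau_\chi(z_i).$
\end{lemma}

\begin{proof}
We work in the group algebra $\mathbb{C}G$, with the involution $(\sum c_xx)^{\dagger}=\sum\overline{c_x}\,x^{-1}$. Put
\[
\sigma_i=\EE_{a\in N}\,z_i^{a},\qquad\sigma=\sigma_1\cdots\sigma_m=\sum_x\mu(x)x .
\]
The coefficient of $1$ in $\sigma^{\dagger}\sigma$ is $\sum_x\mu(x)^2$.

For $\chi\in\Irr(N)$ let $\varepsilon_\chi$ be the corresponding primitive central idempotent of $\mathbb{C}N$. These idempotents have sum $1$, and the coefficient of $1$ in $\varepsilon_\chi$ is $\chi(1)^2/|N|$. Each $\sigma_i$ and each $\sigma_i^{\dagger}$ commutes with $N$, and hence with every $\varepsilon_\chi$.

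As $\sigma_i$ is supported on $z_iN$, we also have $\varepsilon_\chi\sigma_i=\sigma_i\varepsilon_{\chi'}$, where $\chi'$ is the conjugate of $\chi$ by $z_i$. So $\sigma_i\varepsilon_\chi=\sigma_i\varepsilon_{\chi'}\varepsilon_\chi$, which is zero if $\chi'\neq\chi$. Since $\langle\mathbf{z}\rangle N=G$, it follows that $\sigma\varepsilon_\chi=0$ unless $\chi\in\Irr_G(N)$.

Let $\chi\in\Irr_G(N)$. The element $\sigma_i^{\dagger}\sigma_i$ is supported on $N$ and commutes with $N$. It therefore multiplies $\varepsilon_\chi$ by the scalar
\[
\EE_{a,b\in N}\,\frac{\chi(z_i^{-a}z_i^{b})}{\chi(1)}=\tau_\chi(z_i);
\]
here we use $z_i^{-a}z_i^{b}=[ab^{-1},z_i]^{b}$. Applying this for $i=1,\ldots,m$ in turn gives
\[
\sigma^{\dagger}\sigma\,\varepsilon_\chi=\sigma_m^{\dagger}\cdots\sigma_1^{\dagger}\sigma_1\cdots\sigma_m\,\varepsilon_\chi=\prod_{i=1}^{m}\tau_\chi(z_i)\cdot\varepsilon_\chi .
\]
Now sum over $\chi$ and compare the coefficients of $1$.
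\end{proof}

The trivial character contributes $1$ to the sum in Lemma \ref{formula}. In the other terms we keep the $k$ factors belonging to each $y_j$, and bound the remaining factors by $1$. Proposition \ref{second} is thus reduced to the inequality
\begin{equation}\label{goal}
\Sigma:=\sum_{1\neq\chi\in\Irr_G(N)}\chi(1)^2\prod_{j=1}^{d}|\tau_\chi(y_j)|^{k}\leq\frac15 .
\end{equation}

\subsection*{The soluble case}

Suppose that $M$ is abelian, so that $N'\leq Z$. Put
\[
C_j=\{a\in N\mid[a,y_j]\in Z\},\qquad\Delta=\prod_{j=1}^{d}|N:C_j| .
\]
Then $C_j/Z=\Cent_M(y_j)$, and $\Delta\geq|M|\geq2$ by (\ref{centralizers}). Since $Z$ is central in $N$, the map $a\mapsto[a,y_j]$ is a homomorphism from $C_j$ to $Z$. Let $W_j$ be its image, and put $W=W_1\cdots W_d\leq Z$.

\begin{lemma}\label{values}
Let $1\neq\chi\in\Irr_G(N)$. Then $\tau_\chi(y_j)=|N:C_j|^{-1}$ if $W_j\leq\ker\chi$, and $\tau_\chi(y_j)=0$ otherwise.
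\end{lemma}

\begin{proof}
In a representation affording $\chi$, the subgroup $Z$ acts by scalars, through a linear character $\lambda$. The elements of $N$ that act by scalars form a normal subgroup of $G$. This subgroup is not $N$, because a $G$-invariant linear character is trivial on $[N,G]=N$. By Lemma \ref{qmn}(i) it is $Z$.

So if $x\in N\setminus Z$, Schur's lemma provides $u\in N$ with $\lambda([x,u])\neq1$. From $\chi(x)=\chi(x^u)=\lambda([x,u])\chi(x)$ we get $\chi(x)=0$. Consequently
\[
\tau_\chi(y_j)=\frac{1}{|N|}\sum_{a\in C_j}\lambda([a,y_j]),
\]
and the summand is a linear character of $C_j$, which is trivial precisely when $W_j\leq\ker\chi$.
\end{proof}

\begin{lemma}\label{size}
$|N:W|\leq\Delta^2$.
\end{lemma}

\begin{proof}
Since $Z\leq C_j$, we have $[Z,y_j]\subseteq W\leq Z$ for each $j$. So $W$ is normal in $G$ and $Z/W$ is central in $G/W$. We calculate modulo $W$ for the rest of the proof. Thus $Z$ is central in $G$, and $y_j$ centralizes $C_j$.

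The commutator map on $N\times N$ is multiplicative in each variable, and satisfies $[u^g,x]=[u,x^{g^{-1}}]$ for $g\in G$. Fix $u\in N\setminus Z$. Then $N$ is generated by $Z$ and the $G$-conjugates of $u$. It follows that $N'=\{[u,x]\mid x\in N\}$. This is a homomorphic image of $M$, so $|N'|\leq|M|\leq\Delta$.

The map $a\mapsto[a,y_j]N'$ is a homomorphism from $N$ to $N/N'$ which is trivial on $C_j$. The product of the images of these $d$ maps is $[N,G]N'/N'=N/N'$. Hence $|N:N'|\leq\Delta$, and the lemma follows.
\end{proof}

By Lemma \ref{values}, only characters of $N/W$ contribute to $\Sigma$, and each contributes $\chi(1)^2\Delta^{-k}$. The squares of their degrees add up to at most $|N:W|$. Therefore
\[
\Sigma\leq|N:W|\,\Delta^{-k}\leq\Delta^{2-k}\leq2^{2-k}<\frac15 .
\]

\subsection*{The insoluble case}

Suppose finally that $M$ is a direct product of $n\geq2$ simple groups. By Lemma \ref{qmn}(ii), $N$ is a central product of quasisimple groups $S_1,\ldots,S_n$, which $G$ permutes transitively. Conjugation defines an action of $G$ on the external direct product $\widetilde{N}=S_1\times\cdots\times S_n$, and multiplication is a $G$-equivariant epimorphism $\widetilde{N}\rightarrow N$. So we may calculate $\tau_\chi$ in $\widetilde{N}$.

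A non-trivial $\chi\in\Irr_G(N)$ lifts to a $G$-invariant irreducible character $\theta_1\times\cdots\times\theta_n$ of $\widetilde{N}$. By transitivity, all the $\theta_i$ are $G$-conjugates of $\theta=\theta_1$. Hence $\theta$ is non-trivial, $\theta$ determines $\chi$, and $\chi(1)=\theta(1)^n$.

Let $y\in G$ and take $I$ as in Lemma \ref{cycles}(ii). Bounding the factors with $i\notin I$ by $1$, we obtain
\[
|\tau_\chi(y)|\leq\EE_{a\in\widetilde{N}}\prod_{i\in I}\frac{|\theta_i([a,y]_i)|}{\theta(1)}
=\prod_{i\in I}\EE_{x\in S_i}\frac{|\theta_i(x)|}{\theta(1)}\leq\theta(1)^{-\nu(y)},
\]
because $\EE_{x\in S_i}|\theta_i(x)|^2=1$. Lemma \ref{cycles}(i) now gives $\prod_j|\tau_\chi(y_j)|\leq\theta(1)^{-(n-1)}$. As $n\geq2$ and $k\geq s+4$, we have
\[
2n-k(n-1)\leq(4-k)(n-1)\leq-s .
\]
Therefore, by (S2),
\[
\Sigma\leq\sum_{1\neq\theta\in\Irr(S_1)}\theta(1)^{2n-k(n-1)}\leq\sum_{1\neq\theta\in\Irr(S_1)}\theta(1)^{-s}\leq\frac15 .
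\]
This establishes (\ref{goal}) in both cases. Proposition \ref{second} follows, and with it the Key Theorem and all the theorems of \S1.

\end{document}
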